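# The maximal number of contacts of the disordered pinning model at and below criticality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a polymer pinned to a line by an i.i.d. potential, with loop exponent $1+\alpha$, at any temperature for which the quenched and annealed critical points differ. At the quenched critical point we find the exact almost sure upper envelope of the number of contacts. It has size $(\log n)^{3+o(1)}$ in the length $n$, and after normalization by the width of the critical window its constant depends only on $\alpha$. Below the critical point we show that order $\log n$ contacts occur infinitely often, at every temperature and down to the annealed critical point. We also show that the constants in the known upper bounds are asymptotically sharp.

## 1. Introduction

In the disordered pinning model a polymer gains or loses a random energy each time it touches a line. The free energy decides whether the number of contacts is proportional to the length. When it is not, one would like to know how many contacts the rare favorable stretches of the disorder can force. We answer this question at the critical point, and asymptotically as that point is approached from below.

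Let $(\omega_n)_{n\in\mathbb Z}$ be i.i.d. under $\mathbb P$, with mean zero, variance one and all exponential moments finite. Let $\tau$ be a recurrent renewal process with law $P$ and $\tau_0=0$. We assume that $K(n)=P(\tau_1=n)$ is positive for all $n\ge1$ and that
$$K(n)\sim c_K\,n^{-(1+\alpha)}\qquad\text{for some }\alpha,c_K>0.\tag{1.1}$$
Fix $\beta>0$. The free polymer measure $P^h_{n,\omega}$ has density proportional to
$$\exp\Big(\sum_{i=1}^n(\beta\omega_i+h)1_{i\in\tau}\Big)$$
with respect to $P$. The constrained measure $P^{h,c}_{n,\omega}$ is obtained by conditioning on $n\in\tau$. The number of contacts is $\mathcal N_n=|\tau\cap[1,n]|$.

The free energy $f(h)$ is the almost sure exponential growth rate of the partition function. It is convex, vanishes for $h\le h_c$ and is positive for $h>h_c$; see [11]. The annealed critical point is $h_c^{\rm ann}=-\log\mathbb Ee^{\beta\omega_1}$. Our main hypothesis is
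$$h_c>h_c^{\rm ann}.\tag{1.2}$$
It holds for every $\beta>0$ when $\alpha\ge1/2$ [2, 4, 9, 12]. It also holds for every $\alpha>0$ when $\beta$ is large and the disorder is unbounded above [21].

For $h<h_c$, a bound of order $\log n$ on $\mathcal N_n$ goes back to Giacomin and Toninelli [13]. Its almost sure versions are
$$P^{h,c}_{n,\omega}\Big(\mathcal N_n>\frac{1+\alpha+\eta}{h_c-h}\log n\Big)\to0,\qquad P^{h}_{n,\omega}\Big(\mathcal N_n>\frac{\alpha+\eta}{h_c-h}\log n\Big)\to0\tag{1.3}$$
for every $\eta>0$. The first is due to Mourrat [18] and the second to Alexander and Zygouras [3, Lemma 2.2]. The latter authors proved that $\mathcal N_n$ is tight in probability. They also showed that for unbounded disorder, large $\beta$ and a range of $h$, it nevertheless reaches order $\log n$ along a random subsequence. They left open whether this happens for small $\beta$.

At $h=h_c$ the bounds (1.3) say nothing. Lacoin [17] showed, under the hypotheses of the smoothing inequality [14], that $\mathcal N_n\le n^{1/2+\eta}$ in probability.

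To state our result, define the width $\varepsilon_n$ of the critical window by
$$f(h_c+\varepsilon_n)=1/n .$$

**Theorem 1.1.** *Assume (1.2). Then $\varepsilon_n$ is asymptotic to a regularly varying function of $\log n$ of index $-2$. Put*
$$\Gamma=\frac{(1+\alpha)^3-1}{3(1+\alpha)^2},\qquad \Gamma^c=\frac{1+\alpha}{3}.$$
*For $\mathbb P$-a.e. $\omega$ and every $\eta>0$,*
$$\lim_{n\to\infty}P^{h_c}_{n,\omega}\Big(\mathcal N_n>(\Gamma+\eta)\frac{\log n}{\varepsilon_n}\Big)=0,\qquad \limsup_{n\to\infty}P^{h_c}_{n,\omega}\Big(\mathcal N_n>(\Gamma-\eta)\frac{\log n}{\varepsilon_n}\Big)=1 .$$
*The same holds for $P^{h_c,c}_{n,\omega}$ with $\Gamma^c$ in place of $\Gamma$.*

Thus the critical polymer makes $(\log n)^{3+o(1)}$ contacts for infinitely many $n$, and eventually never more. The constants depend neither on the temperature nor on the law of the disorder. For the returns of simple random walk they are $\Gamma=19/54$ and $\Gamma^c=1/2$.

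Our second theorem settles the question left open in [3], and shows that (1.3) is asymptotically sharp.

**Theorem 1.2.** *(i) For every $\beta>0$ and $h>h_c^{\rm ann}$ there is $c>0$ such that a.s. $\limsup_nP^h_{n,\omega}(\mathcal N_n>c\log n)=1$.*

*(ii) Assume (1.2) and let $\eta>0$. For every $h<h_c$ close enough to $h_c$, a.s.*
$$\limsup_{n\to\infty}P^{h,c}_{n,\omega}\Big(\mathcal N_n>\frac{1+\alpha-\eta}{h_c-h}\log n\Big)=\limsup_{n\to\infty}P^{h}_{n,\omega}\Big(\mathcal N_n>\frac{\alpha-\eta}{h_c-h}\log n\Big)=1 .$$

Here is where the constants come from. Put $\theta=1/(1+\alpha)$. We will show that a critical environment which forces many contacts within a length $n^a$ costs $\theta\varepsilon_{n^a}$ per contact in log-probability. Each factor $n^{da}$ of freedom in the choice of the endpoint can be spent on such an environment at distance $n^a$ from it. Since $\varepsilon_{n^a}\sim a^{-2}\varepsilon_n$, the total is
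$$\frac{\log n}{\theta\,\varepsilon_n}\int_{a_*}^1a^2\,da .\tag{1.4}$$
For the constrained polymer $a_*=0$. For the free polymer $a_*=\theta$, because a factor $n^\theta$ is needed to draw it to the endpoint at all.

The proof requires a description of the whole critical window. In particular it yields $f(h_c+\varepsilon)=\exp(-\varepsilon^{-1/2+o(1)})$, the singularity predicted by Tang and Chaté [20] and by Derrida and Retaux [10]. For the max-type recursion proposed in [10] as a toy model, the critical manifold was found in [8], the exponent $1/2$ in [6], and the order of the critical survival probability in [1]. Those proofs use exact identities that the pinning model lacks. The limit equation (4.1) below and its exponential solutions come from [10]; see also [7].

We also borrow the rare stretch strategy of [5, 14] and the fractional moment criterion of [9]. Our use of a threshold moment in Section 2 follows the work of Junk and Lacoin on directed polymers [15, 16].

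Sections 2–6 prove Theorem 1.1, and Section 7 proves Theorem 1.2.

## 2. Proof of Theorem 1.1: a starting scale

We assume (1.2) until the end of Section 6. Constants $C,c>0$ may change from line to line, and subscripts record additional dependence. We omit integer parts where they play no role.

Put $\gamma=1/(2\theta)$, $w_i=e^{\beta\omega_i+h}$ and $K^+(n)=\sum_{m>n}K(m)$. The *weight* of a set $\{t_0<\dots<t_r\}$ is $\prod_iw_{t_i}\prod_iK(t_i-t_{i-1})$. Let $Z_{a,b}$ be the total weight of the sets with minimum $a$ and maximum $b$. The constrained partition function is $Z_n=Z_{0,n}/w_0$, and the free one is $\sum_{m\le n}Z_mK^+(n-m)$. With $C_K=\sup_nn^{1/\theta}K(n)$ we have
$$K(n)\le C_K(da)^{-\gamma}\qquad\text{if }n\ge\max(d,a).\tag{2.1}$$

For a *block* $B=(s,s+n]\cap\mathbb Z$ define
$$S(B)=\sum_{1\le a\le b\le n}Z_{s+a,s+b},\qquad Y(B)=c_Kn^{-1/\theta}S(B),\qquad X(B)=\theta\log Y(B),$$
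$$\hat Y(B)=C_K\sum_{1\le a\le b\le n}a^{-\gamma}Z_{s+a,s+b}\,(n+1-b)^{-\gamma}.$$
Up to constants, $Y(B)$ is the factor gained by a nearby polymer that makes a detour through $B$. The variable $\hat Y\ge Y$ controls short jumps across the ends of $B$. By (2.1), adjacent blocks satisfy
$$1+\hat Y(B\cup B')\le(1+\hat Y(B))(1+\hat Y(B')).\tag{2.2}$$
We write $\langle\cdot\rangle_B$ for the average over nonempty subsets of $B$ in proportion to their weight, and $\mathcal N(B)$ for the number of contacts in $B$.

Suppose that $\mathbb P(X(B)\ge x)\ge q$ for blocks of length $n$. Select such blocks independently with density $q$, and let the polymer visit exactly those. Jensen's inequality for the gaps gives the rare stretch bound
$$f(h)\ge\frac q{\theta n}(x+\log q-C).\tag{2.3}$$

The proof goes as follows. We follow the measure $e^x\mathbb P(X\in dx)$ as the length $e^t$ of the block grows. This section finds a scale at which its mass is small. Section 3 shows that the mass then decays like $1/t$, and Section 4 identifies the scaling limit throughout the critical window. The limit blows up at a finite time. Control before that time gives the upper bound in Theorem 1.1. In Section 5 the blow-up is used to build environments that force many contacts, and this gives the lower bound.

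**Lemma 2.1.** *Let $\zeta_i\ge0$ be i.i.d. with all positive moments finite, and suppose $\mathbb E\zeta_1^p>1$ for some $p>0$. There is $x>0$ with $\mathbb P(\zeta_1\cdots\zeta_i\ge e^{ix})\ge e^{-pix}$ for all large $i$.*

*Proof.* Under the law tilted by $\zeta_1^p$, the mean $x_0$ of $\log\zeta_1$ satisfies $px_0\ge\log\mathbb E\zeta_1^p>0$. Take $x=x_0-\eta$. By the law of large numbers for the tilted law, the probability is at least $\frac12(\mathbb E\zeta_1^p)^ie^{-pi(x_0+\eta)}$. This suffices for small $\eta$. ∎

Since $Z_{i\ell}$ dominates a product of $i$ independent copies of $Z_\ell$, we obtain the following. If $\mathbb EZ_\ell^p>1$ for some $\ell$, then for every large $y$
$$\mathbb P(Z_m\ge y)\ge cy^{-p}\qquad\text{for some }m=O(\log y).\tag{2.4}$$

For the rest of this section $h=h_c$. Let
$$p_*=\sup\{p>0:\ \mathbb EZ_n^p\le1\text{ for all }n\}.$$

**Lemma 2.2.** *We have $\theta\le p_*<1$ and $\mathbb P(\sup_nZ_n\ge z)\le z^{-p_*}$ for all $z>0$. Moreover,*
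$$M:=1+\sup_B\mathbb E\big[e^{X(B)}(1+X(B)_+)\big]<\infty .$$

*Proof.* If $\mathbb EZ_\ell^p>1$ with $p<\theta$, then (2.3), (2.4) and $S((0,m])\ge Z_m$ give $f(h_c)>0$. Hence $p_*\ge\theta$. By (1.2), $\mathbb EZ_n$ grows exponentially, so $p_*<1$. By continuity and Jensen's inequality, $\mathbb EZ_n^p\le1$ for all $p\le p_*$.

Let $z>1$ and $q=\mathbb P(\max_{n\le m}Z_n\ge z)$. Restart $i$ times at the first passage above $z$. This gives
$$q^i\le\mathbb P\big(\max_{n\le im}Z_n\ge z^i\big)\le im\,z^{-ip_*},$$
so $q\le z^{-p_*}$.

Let $B_1,B_2,\dots$ be consecutive blocks of length $n$. Let $J$ be a stopping time for this sequence with values in $\{1,\dots,m,\infty\}$. Apply the rule $J$ successively $i$ times, visit the selected blocks, and end at the site following the last one. An advance by $j$ blocks costs a factor at least $c(jn)^{-1/\theta}$. Therefore
$$c_n\big(c\,\mathbb E[J^{-1}e^{X(B_J)};J<\infty]\big)^i\le\sum_{1\le l\le imn+1}\mathbb EZ_l^\theta\le imn+1,$$
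and so $\mathbb E[J^{-1}e^{X(B_J)};J<\infty]\le C$.

The choice $J=1$ gives $\mathbb Ee^X\le C$. Hence $\sum_j\mathbb P(X\ge A+\log j)\le1/2$ for some constant $A$. Now let $J$ be the first $j\le m$ with $X(B_j)\ge A+\log j$, and let $m\to\infty$. This gives $\mathbb E[e^X(X-A)_+]\le C$. ∎

**Lemma 2.3.** *We have $p_*=\theta$. Moreover, $W_n=\sum_{m=0}^nZ_m$ satisfies $\mathbb EW_n^\theta\le n^{o(1)}$.*

*Proof.* Take $y=(2n)^{1/p_*}$. By (2.4), with $p$ decreasing slowly to $p_*$, there is $m=n^{o(1)}$ such that $q=\mathbb P(Z_m\ge y)\ge n^{-o(1)}y^{-p_*}$. Also $q\le1/(2n)$.

Put $\zeta_a=Z_{a,a+m}/w_a$ for $0\le a\le n$, and let $\xi_a\ge0$ depend only on the sites up to $a$. Consider the event that $a$ is the last index in its class modulo $m$ with $\zeta_a\ge y$. It has probability at least $q/2$ and is independent of $\xi_a$. Within one class these events are disjoint. So for every nondecreasing $g\ge0$,
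$$\sum_{a=0}^n\mathbb Eg(y\xi_a)\le\frac{2m}q\,\mathbb Eg\big(\max_a\xi_a\zeta_a\big).\tag{2.5}$$

Take $\xi_a=Z_a$ and $g=1_{[yz,\infty)}$. Lemma 2.2 gives $\sum_{a\le n}\mathbb P(Z_a\ge z)\le n^{o(1)}z^{-p_*}$, uniformly in $z$. Using this for $z\ge n^{-1/p_*}$, we get
$$\sum_{a\le n}\mathbb EZ_a^p\le n^{1-p/p_*+o(1)}\qquad(p<p_*).$$

Suppose $p_*>\theta$. For $p\in(\theta,p_*)$ put, as in [9],
$$\varrho_r=\mathbb E[w_0^p]\sum_{j<r}\mathbb EZ_j^p\sum_{i\ge r-j}K(i)^p .$$
Then $\sum_{r\le n}\varrho_r\le n^{1-p/p_*+(2-p/\theta)_++o(1)}$, which is $o(n)$ for $p$ close to $p_*$. So $\varrho_r<1$ for some $r$, and this persists for $h$ slightly above $h_c$. Decomposing at the last contact in $[0,l-r]$ gives $\mathbb EZ_l^p\le\varrho_r\max_{a\le l-r}\mathbb EZ_a^p$ for $l\ge r$. Thus $f(h)=0$ for some $h>h_c$, a contradiction.

Finally, use (2.5) with $g(x)=x^\theta$ and $\xi_a=\sum_{a-n\le b\le a}Z_{b,a}$, which has the law of $w_0W_n$. The maximum is at most $S([-n,2n])$, whose $\theta$-moment is $O(n)$ by Lemma 2.2. The bound on $W_n$ follows. ∎

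**Proposition 2.4.** $\liminf_{m\to\infty}\mathbb E\hat Y((0,m])^\theta=0$.

*Proof.* Let $\eta>0$ be small. By Lemma 2.3, $n^{-\eta}\mathbb EW_n^\theta\to0$. Considering record minima, we find arbitrarily large powers of two $n$ with
$$\mathbb EW_{4n}^\theta\le(4n/r)^\eta\,\mathbb EW_r^\theta\qquad\text{for all powers of two }r\le2n.$$

Let $\Sigma_r=\sum_{1\le a\le r}\sum_{a\le b\le2n}Z_{a,b}$. We have $W_{4n}\ge W_r(1+U)$, where $U$ is an independent copy of $cr^{-1/\theta}\Sigma_r$. Hence $\mathbb E\min(U,U^\theta)\le C((4n/r)^\eta-1)$. Jensen's inequality on $\{U\le1\}$ now gives
$$\mathbb E\Sigma_r^\theta\le C\eta^\theta r\,(n/r)^{\theta/4}.$$

For $m\in(n,2n]$, let $T_m(r,r')$ be the $\theta$-moment of the sum of $Z_{a,b}$ over $1\le a\le r$ and $m-r'<b\le m$. By reflection it is symmetric in $r,r'$. Summing over powers of two,
$$\mathbb E\hat Y((0,m])^\theta\le C\sum_{r\le r'\le2n}(rr')^{-1/2}T_m(r,r').$$
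A pair $(a,b)$ is counted for at most $r'$ values of $m$. By concavity, the average of $T_m(r,r')$ over $m$ is therefore at most $(r'/n)^\theta\mathbb E\Sigma_r^\theta$. So the average of $\mathbb E\hat Y((0,m])^\theta$ is at most
$$C\eta^\theta\sum_{r\le r'\le2n}(r/r')^{1/2-\theta/4}(r'/n)^{3\theta/4}\le C\eta^\theta .\qquad∎$$

## 3. Proof of Theorem 1.1: renormalization

Join $N$ consecutive blocks of length $n$, where $N$ is large, and put $k=\log N$. A superscript $+$ refers to the joined block. Until $N$ is fixed after Lemma 3.4, constants without the subscript $N$ do not depend on $N$. None of them depends on $h$.

Sorting sets according to the collection $I$ of blocks they meet, we get
$$Y^+=N^{-1/\theta}\sum_{I\ne\emptyset}Y_I,\qquad Y_{\{i\}}=Y_i,\qquad Y_I\le\prod_{i\in I}\hat Y_i .\tag{3.1}$$
For $I=\{i,i+l\}$ with $l\ge2$, (1.1) gives
$$Y_I=l^{-1/\theta}\,Y_iY_{i+l}\;e^{O(1/l)+o(1)}\qquad(n\to\infty).\tag{3.2}$$
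In the same way,
$$\hat Y^+\le C\sum_{1<i<N}(i(N-i))^{-\gamma}Y_i+CN^{-\gamma}(\hat Y_1+\hat Y_N)+\sum_{|I|\ge2}\prod_{i\in I}\hat Y_i .\tag{3.3}$$

We carry a parameter $\lambda\in[0,k^{-2}]$, whose positive values are needed only for Proposition 4.4. Put $p=\theta(1-\lambda)$, and define measures on $\mathbb R$ by
$$\mu(\varphi)=\mathbb E[Y^p\varphi(\theta\log Y)],\qquad\hat\mu(\varphi)=\mathbb E[\hat Y^p\varphi(\theta\log\hat Y)].$$
Let $\delta,\hat\delta$ be their masses and $\nu$ the restriction of $\mu$ to $(0,\infty)$. Let $b=\mathbb E\min(1,Y)^p$. A subscript $j$ refers to the length $n_j=n_0N^j$.

Call $\psi>0$ *admissible* if it is nondecreasing and $\log\psi$ is $\alpha$-Lipschitz. An example is $\psi_q(x)=(q/\alpha+x_+)^q$. Put $Q(\psi)=2^N\sum_{r=2}^N\hat\mu^{*r}(\psi)$.

**Lemma 3.1.** *There is $C_0\ge1$ such that for all large $N$ and all admissible $\psi$,*
$$\mu^+(\psi)\le N^\lambda\mu(\psi(\cdot-k))+Q(\psi),\qquad\hat\mu^+(\psi)\le C_0\mu(\psi)+\tfrac14\hat\mu(\psi)+Q(\psi).\tag{3.4}$$
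*Put $\|\psi\|=\max\{2C_0\mu(\psi),\hat\mu(\psi)\}$ and $D=\|1\|$. Then $\|\psi\|^+\le N^\lambda\|\psi\|+2C_0Q(\psi)$. If $D$ is small in terms of $N$, then*
$$D^+\le N^\lambda D+CkD^2 .\tag{3.5}$$
*Along consecutive indices $j_1\le j\le j_2$ at which $D_j$ is this small,*
$$\sum D_j\le C\Big(D_{j_1}+\sum\delta_j\Big).\tag{3.6}$$

*Proof.* The function $\Phi(y)=y^p\psi(\theta\log y)$ increases while $\Phi(y)/y$ does not, so $\Phi$ is subadditive. Also $\Phi(sy)\le s^p\Phi(y)$ for $s\le1$. Apply it to (3.1) and (3.3). Since $\sum_i(i(N-i))^{-1/2}\le C$, we obtain (3.4), and the bound on $\|\psi\|^+$ follows.

For $\psi=1$, (3.2) improves the first inequality to $\delta^+\le N^\lambda\delta+Ck\hat\delta^2+C_N\hat\delta^3$. The second gives $\hat\delta^+\le C_0\delta+\hat\delta/2$. These two bounds imply (3.5) and (3.6). ∎

**Lemma 3.2.** *Suppose that $D_j\le Ad$ and $\lambda\le Ad$ along at most $A/d$ consecutive indices, with $d$ small. Then the sum of the $b_j$ over these indices is at most $C_{A,N}\sqrt d$.*

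*Proof.* Let $c_0=\min(\alpha,1/5)$ and $b^\circ=\mu(e^{-c_0|x|})$. The function $\psi=1/(1+e^{-c_0x})$ is admissible, and $\psi(x)-\psi(x-k)\ge ce^{-c_0|x|}$. Therefore
$$\mu^+(\psi)\le\mu(\psi)-cb^\circ+C_N(D^2+\lambda D).\tag{3.7}$$
Summing gives $\sum b_j^\circ\le C_{A,N}d$. Separating the event $Y^p\le d^2$ gives $b\le d^2+d^{-1/2}b^\circ$, and the lemma follows. ∎

The next lemma is the basic expansion. Its main term carries a factor $k$, while the error caused by adjacent blocks does not.

**Lemma 3.3.** *Let $\varphi$ be $1$-Lipschitz and vanish on $(-\infty,0]$, and put $\psi(x)=1+\min(x_+,\sup|\varphi|)$. If $\hat\delta\le1$ and $n$ is large in terms of $N$, then*
$$\big|\nu^+(\varphi)-N^\lambda\nu(\varphi(\cdot-k))-k\,\nu*\nu(\varphi)\big|\le\big(C\hat\delta+C_N(b+\hat\delta^2)\big)\hat\mu(\psi)+C_N\delta^2 .$$

*Proof.* Put $\Phi(y)=y^p\varphi(\theta\log y)$ and $\Psi(y)=y^p\psi(\theta\log y)$. We have $|\Phi'(y)|\le\Psi(y)/y\le C\Psi(r)/r$ for $y\ge r$, and $|\Phi(y)|\le C\Psi(r)$ for $y\le2r$. Hence
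$$|\Phi(y+r)-\Phi(y)|\le C\Psi(r)\qquad(y,r\ge0).$$
So deleting a term $r$ from (3.1) changes $\mathbb E\Phi(Y^+)$ by at most $C\,\mathbb E\Psi(r)$. Note also that $\Psi(yy')\le\Psi(y)y'^p+y^p\Psi(y')$.

Deleting the $N-1$ adjacent pairs costs at most $CN\cdot N^{\lambda-1}\hat\delta\hat\mu(\psi)$. Deleting all $I$ with $|I|\ge3$ costs at most $C_N\hat\delta^2\hat\mu(\psi)$.

Call a block *large* if $Y_i>1$. Since $b=\mathbb E[Y^p;Y\le1]+\mathbb P(Y>1)$, each of the following deletions costs at most $C_Nb\,\mu(\psi)$:

- the pairs containing a block that is not large;
- the single terms of blocks that are not large, when some block is large;
- all single terms, when at least two blocks are large;
- all terms, when at least three blocks are large.

If no block is large, what remains is at most $N^{1-1/\theta}<1$, where $\Phi$ vanishes. Otherwise at most one term remains. It comes from the only large block, or from the only two large blocks. At the same cost we may then drop the requirement that the other blocks are not large.

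The single terms now give exactly $N^\lambda\nu(\varphi(\cdot-k))$. By (3.2), a large pair at distance $l\ge2$ gives the expectation of
$$(Nl)^{-1}\big(1+O(1/l+1/k)\big)\,Y_i^pY_{i+l}^p\,\big(\varphi(X_i+X_{i+l})+O(k)\big).$$
Finally, $\sum_{l=2}^{N-1}(N-l)/(Nl)=k+O(1)$ and $\nu*\nu(|\varphi|)\le2\delta\mu(\psi)$. ∎

For the rest of this section $\lambda=0$. We first show that a small mass cannot stay at the same level for long.

**Lemma 3.4.** *There are $N$ and $d_*>0$ such that the following cannot all hold, for any $h$ and $j$:*

- *$n_0\ge1/d_*$ and $d:=D_0\le d_*$;*
- *$D_i\ge d/2$ and $\mu_i(x_+)\le M$ for all $i\le j$;*
- *$k\sum_{i<j}D_i\ge N$.*

*Proof.* Suppose not. Let $N\to\infty$ along counterexamples in which $d$ and $1/n_0$ tend to zero as fast as we wish in terms of $N$.

Fix $A\ge1$, and stop at the first $j$ with $k\sum_{i<j}D_i\ge A$. Then $kj\le2(A+1)/d$, and $D_i\le C_Ad$ for $i\le j$ by (3.5). Fix a small $\xi_0>0$, and put
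$$\xi=\xi_0d,\qquad\varphi(x)=\sin(\xi x_+)/\xi,\qquad U_i=\tfrac12-\nu_i(\varphi).$$
We have $\nu*\nu(\varphi)=2\nu(\cos\xi x)\nu(\varphi)$. Since $\nu((0,k])\le Nb$, we also have
$$\nu(\varphi(\cdot-k))=\nu(\varphi)-k\nu(\cos\xi x)+O_N(b+\xi\delta).$$
In Lemma 3.3, $\hat\mu_i(\psi)\le(1+1/\xi)D_i\le C_{A,\xi_0}$. With Lemma 3.2 this gives
$$U_{i+1}=\big(1+2k\nu_i(\cos\xi x)\big)U_i+e_i,\qquad\sum_{i<j}|e_i|\le\frac{C_{A,\xi_0}}k+C_{A,\xi_0,N}\sqrt d\to0 .$$

Now $\nu_i(\cos\xi x)\ge\delta_i-b_i-\xi M$. By (3.6), $k\sum_{i<j}\nu_i(\cos\xi x)\ge cA$ provided $\xi_0$ is below a constant independent of $A$. The partial products of the multipliers are bounded below in terms of $A$, and $|U_j|\le M+1$. Hence $\limsup|U_0|\le(M+1)e^{-cA}$. Since $A$ is arbitrary, $U_0\to0$.

The images of $d^{-1}\nu_0$ under multiplication by $d$ have mass at most $1$ and first moment at most $M$. A weak limit $\rho$ on $[0,\infty)$ satisfies $\rho(\sin\xi_0x)=\xi_0/2$ for all small $\xi_0$. So $\rho(x)=1/2$ and $\rho(\xi_0x-\sin\xi_0x)=0$. These two statements are incompatible. ∎

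Fix this $N$; constants may depend on it from now on. By Proposition 2.4 and continuity in $h$, we can choose a large $n_0$ and $h_1>h_c$ such that $D_0$ is as small as we like for all $h\le h_1$.

**Proposition 3.5.** *If $h\le h_1$ and $\mu_i(x_+)\le M$ for all $i\le j$, then*
$$D_j\le C/(j+1),\qquad\hat\mu_j(x_+^r)\le C(j+1)^{r-1}\quad(1\le r\le4).\tag{3.8}$$
*In particular (3.8) holds for all $j$ when $h\le h_c$. At $h=h_c$ we also have $\liminf_j\mu_j(x_+)>0$.*

*Proof.* Start from an index where $D$ has a small value $d$. By Lemma 3.4 and (3.5), it falls below $d/2$ within $C/d$ steps, and meanwhile stays below $Cd$. Iterating proves the first bound, and shows that $D$ always remains small.

Since $Q(\psi_1)\le CD\hat\mu(\psi_1)$, we have
$$\hat\mu^+(\psi_1)\le C_0\mu(\psi_1)+\tfrac12\hat\mu(\psi_1).\tag{3.9}$$
So $\|\psi_1\|$ stays bounded. For an integer $q\ge4$, expand $(\sum_i(q/\alpha+(x_i)_+))^q$, and interpolate the intermediate moments between orders $1$ and $q$. This gives
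$$\|\psi_q\|^+\le(1+CD)\|\psi_q\|+C_q(1+\|\psi_q\|)^{(q-2)/(q-1)},$$
with $C$ independent of $q$. For large $q$, the sequence $y_j=(1+\|\psi_q\|_j)^{1/(q-1)}$ therefore satisfies $y_{j+1}\le(1+\frac1{2(j+1)})y_j+C_q$. Thus $y_j\le C(j+1)$, and (3.8) follows by interpolation.

Now let $h=h_c$, and suppose that $\liminf\mu_j(x_+)=0$. By (3.4), $\mu_{j+1}(\psi_1)\le\mu_j(\psi_1)+o(1)$. Together with (3.9) this gives $\liminf\|\psi_1\|_j=0$.

For $0<\zeta\le\alpha$ consider the admissible functions
$$\varphi=e^{\zeta x_+},\qquad\psi=1/\alpha+(\varphi-1)/\zeta .$$
They satisfy $\varphi\le\alpha\psi$, $\varphi(x+x')\le\varphi(x)\varphi(x')$ and $\psi(x+x')\le\psi(x)\varphi(x')+\psi(x')$. Also $\psi(x)-\psi(x-k)\ge c\varphi(x)$ for $x\ge k$. So as long as $\hat\mu(\psi)\le\eta_0$, a small constant, (3.9) holds for both functions and
$$\mu^+(\psi)\le\mu(\psi)-c\mu(\varphi)+Cb+C\eta_0\hat\mu(\varphi).$$
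The constants do not depend on $\zeta$. It follows that $\mu(\psi)+(c/C_0)\hat\mu(\varphi)$ increases by at most $Cb$ per step. Moreover $\sum_jb_j<\infty$, by Lemma 3.2 on dyadic ranges.

Choose $j$ large with $\|\psi_1\|_j$ much smaller than $\eta_0$, and then $\zeta$ so small that $\|\psi\|_j\le2\|\psi_1\|_j$. By induction, $\hat\mu(\psi)\le\eta_0$ at all later indices. Then $\mathbb EZ_{n_i}^{\theta(1+\zeta)}$ grows at most polynomially in $n_i$. But $p_*=\theta$ and supermultiplicativity force exponential growth, a contradiction. ∎

We also need to control a block next to a contact. For $B=(s,s+n]$ put
$$V(B)=\sum_{1\le a\le b\le n}a^{-2\gamma}Z_{s+a,s+b}\Big(\frac n{n+1-b}\Big)^\gamma,$$
and let $V'(B)$ be its mirror image. Let $\mathcal P_j$ be the partition of $(0,n_j]$ consisting of $(0,n_0]$ and, for each $i<j$, the $N-1$ blocks of length $n_i$ in $(n_i,n_{i+1}]$.

**Lemma 3.6.** *We have $V((0,n_j])\le C\prod_{B\in\mathcal P_j}(1+C\hat Y(B))$. These variables are tight, uniformly in $j$ and $h\le h_c$.*

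*Proof.* Let $a$ and $d$ denote the positions of a site counted from the left and right ends of its own block. A jump from a block of length $s$ to a later block of length $s'$ costs at most $C(s/s')^\gamma(da)^{-\gamma}$. Indeed, this follows from (2.1) if $s'\le Ns$, and otherwise the jump has length at least $s'/2$. The initial factor in $V$ is at most $Cs^{-\gamma}a^{-\gamma}$, where $s$ is the length of the first block visited. The final factor is at most $Cs^\gamma d^{-\gamma}$, where $s$ is the length of the last one. The powers of the lengths cancel, which proves the inequality.

For tightness it suffices to take $h=h_c$. There (3.7) gives $\sum_jb_j^\circ<\infty$. Apply the concave function $\Psi(y)=\min(y^{\theta(1+c_0)},y^{\theta(1-c_0)})$ to (3.3). As $N$ is large, this gives
$$\mathbb E\Psi(\hat Y^+)\le Cb^\circ+\tfrac12\mathbb E\Psi(\hat Y)+CD^2 .$$
Since $\Psi(y)\ge\min(1,y)$, the numbers $\mathbb E\min(1,\hat Y((0,n_j]))$ are summable. So the products converge a.s. ∎

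## 4. Proof of Theorem 1.1: the critical window

Let $T_a$ move a measure on $(0,\infty)$ to the left by $a$, discarding the part that leaves $(0,\infty)$. The Derrida–Retaux equation, in integrated form, is
$$\rho_s=T_{s-\sigma}\rho_\sigma+\int_\sigma^sT_{s-r}(\rho_r*\rho_r)\,dr\qquad(\sigma<s).\tag{4.1}$$
For $u\in\mathbb R$ it has the solution
$$\rho^u_s(dx)=-\kappa_u'(s)\,e^{-\kappa_u(s)x}\,dx,\qquad\kappa_u(s)=\sqrt u\cot(s\sqrt u/2),\tag{4.2}$$
defined while $us^2<4\pi^2$. For $u\le0$ the formula is read by analytic continuation. When $us^2<\pi^2$ its first moment is $\mathsf m(us^2)$, where
$$\mathsf m(y)=\frac1{2\cos^2(\sqrt y/2)}=\frac12+\frac y8+O(y^2).$$
The function $\mathsf m$ increases from $0$ to $\infty$ on $(-\infty,\pi^2)$.

Let $t\to\infty$, with $h=h(t)$ and $\lambda=\Lambda/t$ for a fixed $\Lambda\ge0$. For $s>0$ put $j=\lfloor st/k\rfloor$, and define $\nu^t_s(\varphi)=t\,\nu_j(\varphi(\cdot/t))$.

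**Lemma 4.1.** *Suppose that $tD_j$ and $\|\psi_1\|_j$ are bounded, locally uniformly for $s$ in an interval $I\subset(0,\infty)$. Along a subsequence there is a solution $(\rho_s)_{s\in I}$ of (4.1) such that*
$$\nu^t_s(\varphi)\to\rho_s(e^{-\Lambda x}\varphi)$$
*for all bounded Lipschitz $\varphi$ vanishing on $(-\infty,0]$, locally uniformly in $s$. Moreover, $\int t\delta_j\,ds\to\int\rho_s(e^{-\Lambda x})\,ds$ over compact subintervals.*

*Proof.* Apply Lemma 3.3 to $t\varphi(\cdot/t)$. Each step changes $\nu^t_s(\varphi)$ by $O(1/t)$. The masses and first moments are bounded, so subsequential limits exist.

For $\varphi=\min(x_+,\zeta)$ we have $\varphi(x)-\varphi(x-k/t)=k/t$ on $[k/t,\zeta]$. Summing Lemma 3.3 for this function, and using Lemma 3.2, gives
$$\limsup_t\int\nu^t_s((0,\zeta])\,ds\le C\zeta$$
over compact subintervals. So, on average over $s$, no mass accumulates at zero. This and Lemma 3.2 prove the last assertion. They also allow passage to the limit in time integrals of $\nu^t_s*\nu^t_s$.

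Now iterate Lemma 3.3 with $N^q$ in place of $N$, applying it to translates of $\varphi$. We obtain a Riemann sum for (4.1), tested against $e^{-\Lambda x}\varphi$. There are $O(t/q)$ steps, and the constant $C$ in Lemma 3.3 does not depend on $q$. The total error is therefore $O(1/q)+o(1)$. Let $t\to\infty$ and then $q\to\infty$. ∎

The next lemma classifies the limits. Its proof is modeled on Jost function arguments, since (4.1) also occurs in inverse spectral theory [19].

**Lemma 4.2.** *Let $(\rho_s)_{0<s<s_0}$ solve (4.1), and put $m_r(s)=\rho_s(x^r)$. Suppose that $m_r(s)\le Cs^{r-1}$ for $0\le r\le4$, and that $\liminf_{s\to0}m_1(s)>0$. Then $\rho_s=\rho_s^u$ for some $u\in\mathbb R$.*

*Proof.* For smooth $\varphi$ with $\varphi(0)=0$ and at most cubic growth, (4.1) gives $\frac d{ds}\rho_s(\varphi)=\rho_s*\rho_s(\varphi)-\rho_s(\varphi')$ for a.e. $s$. In particular
$$m_1'=m_0(2m_1-1),\qquad m_3'=2m_0m_3+3(2m_1-1)m_2 .\tag{4.3}$$
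Near zero, Hölder's inequality gives $m_0\ge c/s$ and $m_3\ge cs^2$. Let $E>0$ solve $E'=2m_0E$, so that $E(0+)=0$. Then $m_1-\frac12=c_1E$ and $(m_3/E)'=6c_1m_2$. Hence $m_3/E$ has a limit $c_3$ at zero. We have $c_3>0$, since otherwise $m_3=o(s^2)$. So $E\asymp s^2$ near zero.

For $\operatorname{Re}z\ge0$ put
$$H_s(z)=\rho_s(1-e^{-zx}),\qquad F_s(z)=\exp\int_0^sH_r(z)\,dr .$$
Since $\operatorname{Re}H_r\ge0$ and $|H_r|\le C\min(|z|,1/r)$, we have $1\le|F_s(z)|\le C_s(1+|z|)^C$. The function $G=z/2-H$ satisfies $\partial_sG=G^2+2m_0G-z^2/4$.

For imaginary $z$, let $\Delta_s=G_s(z)-G_s(-z)$. Then $\partial_s\Delta=(2m_0-H(z)-H(-z))\Delta$. So $\Delta_sF_s(z)F_s(-z)/E(s)$ does not depend on $s$. Since $\Delta_s=(1-2m_1)z-m_3z^3/3+O(m_4|z|^4)$, letting $s\to0$ gives
$$\Delta_sF_s(z)F_s(-z)=E(s)\Pi(z),\qquad\Pi(z)=-2c_1z-c_3z^3/3 .\tag{4.4}$$

The logarithmic derivative in $s$ of $e^{zs}F_s(-z)/F_s(z)$ is $\Delta_s$. Integrating with the help of (4.4),
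$$F_s(-z)=F_s(z)\Big(e^{-zs}+\Pi(z)\int_0^sE(r)e^{-z(s-r)}F_r(z)^{-2}\,dr\Big).$$
The right side is analytic for $\operatorname{Re}z>0$, continuous up to the imaginary axis, and polynomially bounded. By the theorems of Morera and Liouville, $F_s$ is a polynomial. On the imaginary axis $\Delta_s=z+O(1)$, so (4.4) shows that its degree is one.

Thus $F_s(z)=1+z/\kappa(s)$, where $1/\kappa(s)=\int_0^sm_1$. Differentiating in $s$ identifies $H_s$, and shows that $\rho_s$ has density $m_1\kappa^2e^{-\kappa x}=-\kappa'e^{-\kappa x}$. The first equation in (4.3) then says that $u=-2\kappa'-\kappa^2$ is constant. Since $\kappa(0+)=\infty$, we get $\kappa=\kappa_u$. ∎

At $h=h_c$, Proposition 3.5 gives limits on $(0,\infty)$ whose first moments are bounded above and away from zero. So $u=0$, and $\mu_j(x_+)\to1/2$. We now relate $u$ to $h-h_c$.

**Proposition 4.3.** *There is a nonincreasing function $\chi$, regularly varying of index $-2$, with the following property. Let $v\in\mathbb R$, $\lambda=0$ and $h=h_c+(v+o(1))\chi(t)$. Then for some $\sigma_0>0$, (3.8) holds for $kj\le\sigma_0t$, and $\nu^t_s\to\rho_s^{4\pi^2v}$ for $0<s\le\sigma_0$ in the sense of Lemma 4.1.*

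*Proof.* Let $g_t(h)=\mu_j(\log(1+e^x))$ with $j=\lfloor t/k\rfloor$. This function is convex and increasing in $h$, and $0\le g_t-\mu_j(x_+)\le\delta_j$. Put
$$\epsilon(t)=\sup\{\epsilon\ge0:\ g_{t'}(h_c+\epsilon)\le M\text{ for all }t'\le t\}.$$
This function is positive and nonincreasing. It tends to zero because $f>0$ above $h_c$.

By Jensen's inequality,
$$\langle\mathcal N^2\rangle_B\le C\epsilon^{-2}\langle e^{\epsilon\mathcal N}\rangle_B^\theta=C\epsilon^{-2}e^{X(h+\epsilon)-X(h)} .$$
Differentiating $g_t$ twice, we deduce
$$g_t''(h)\le C\epsilon(t)^{-2}\qquad\text{for }h\le h_c+\epsilon(t)/2.\tag{4.5}$$

For any sequence $h(t)\le h_c+\epsilon(t)$, Proposition 3.5 and Lemma 4.1 give subsequential limits on $(0,1]$. If such a limit is $\rho^u$, we call $u$ a *parameter* of the sequence. In that case $g_{st}(h(t))\to\mathsf m(us^2)$. This convergence persists for $s>1$ as long as $\mathsf m(us^2)<M$. Indeed, $g$ changes by $O(1/t)$ per step, so the same lemmas apply up to its first passage above $M$.

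The sequence $h_c+\epsilon(t)$ has the single parameter $u_1=\mathsf m^{-1}(M)$. To see this, let $t'\le t$ be a scale at which $g_{t'}=M$. Then $t'\to\infty$, and the limit at scale $t'$ has parameter $u_1$. Its first moment is strictly increasing, so $t'/t\to1$.

We next show that
$$\liminf_{t\to\infty}\epsilon(t)\,g_t'(h_c)>0.\tag{4.6}$$
Fix a small $\vartheta>0$, and define $\epsilon^-(t)$ by $g_t(h_c-\epsilon^-(t))=\frac12-\vartheta^2$. For this sequence, (4.3) shows that every limit has $m_1\ge\frac12-\vartheta^2$ on $(0,1]$. So its parameter is $\mathsf m^{-1}(\frac12-\vartheta^2)<0$.

Let $L\ge2$, and use the convexity of $g_{st}$ for small $s$. Multiplying the displacement from $h_c$ by a factor in $(0,1)$ gives a parameter at most that factor times the old one. Evaluating at $s=L$, we get for large $t$
$$\epsilon^-(Lt)\le2L^{-2}\epsilon^-(t),\qquad\epsilon(Lt)\ge\tfrac12L^{-2}\epsilon(t).$$

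If $\epsilon(t)\le\epsilon^-(t)$, then (4.5) gives $g_t(h_c+\vartheta\epsilon(t))\le\frac12+C\vartheta^2+o(1)$. The corresponding parameters are at most $C\vartheta^2$. Taking $L=c/\vartheta$, we get $\epsilon(Lt)\ge\vartheta\epsilon(t)$ for all large $t$ of this kind.

So for small $\vartheta$, the ratio $\epsilon/\epsilon^-$ does not decrease from $t$ to $Lt$ when it is at most $1$. In any case it decreases at most by a factor $4$. It is therefore bounded below. Convexity gives $g_t'(h_c)\ge(\vartheta^2-o(1))/\epsilon^-(t)$, which proves (4.6).

For small $s$, convexity and (4.6) imply
$$c\limsup_t\frac{\epsilon(t)}{\epsilon(st)}\le\lim_t\big(g_{st}(h_c+\epsilon(t))-g_{st}(h_c)\big)=O(s^2).$$
By (4.5), the function $v\mapsto g_{st}(h_c+v\epsilon(t))$ then has second derivative $O(s^4)$ on $v\le1$. Hence every limit of the sequence $h_c+v\epsilon(t)$ has
$$m_1(s)=\tfrac12+vu_1s^2/8+O_v(s^4).$$
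By Lemma 4.2 its parameter is $vu_1$. Monotonicity in $h$ allows $v+o(1)$ in place of $v<1$.

The first moment $\mathsf m(vu_1L^2)$ equals $M$ exactly when $v=L^{-2}$. So $\epsilon(Lt)/\epsilon(t)\to L^{-2}$. Put $\chi=4\pi^2\epsilon/u_1$. The statement follows by applying the above at scale $\sigma_0t$, with $\sigma_0$ small. ∎

The mass of $\rho_s^u$ becomes infinite at $us^2=\pi^2$, but its density exists until $us^2=4\pi^2$. Moments of order slightly below $\theta$ allow us to reach that time.

**Proposition 4.4.** *Let $0<v<1$ and $0<p<\theta$. At $h=h_c+v\chi(kj)$ we have $\mathbb E\hat Y((0,n_j])^p\to0$ as $j\to\infty$.*

*Proof.* Put $t=kj$ and $u=4\pi^2v$, and take $\sigma<\min(\sigma_0,1)$. Choose $\Lambda$ with $\kappa_u+\Lambda\ge1$ on $[\sigma,1]$, and work with $\lambda=\Lambda/t$. For $y\ge0$,
$$y^{1-\lambda}\le t^{-2(1-\lambda)}+t^{2\lambda}y .$$
So (3.8) shows that $tD$ and $\|\psi_1\|$ are bounded at time $\sigma$ for this $\lambda$ as well. Let $A_0$ bound both $tD$ at time $\sigma$ and $\rho^u_s(e^{-\Lambda x})$ on $[\sigma,1]$.

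By (3.5) there is $\eta>0$ such that a bound $tD\le CA_0$ implies $tD\le2CA_0$ for a further time $\eta$. Suppose that along a subsequence $tD$ first exceeds $3CA_0$ at a time $s_t\le1$. Then $s_t\ge\sigma+\eta$. Up to that time $\|\psi_1\|$ stays bounded by Lemma 3.1, so Lemma 4.1 applies.

The limit solves (4.1) and starts from $\rho^u_\sigma$. By Gronwall's inequality in the norm $\|\rho\|_\Lambda=\int e^{-\Lambda x}|d\rho|$, it equals $\rho^u$. So the average of $t\delta$ over $[s_t-\eta,s_t]$ is at most $A_0+o(1)$. By (3.6), $tD\le CA_0$ somewhere in this interval, provided $C$ was chosen large. This contradicts the definition of $s_t$.

Hence $\mathbb E\hat Y^{\theta(1-\lambda)}=O(1/t)$ at time $1$, and Jensen's inequality completes the proof. ∎

## 5. Proof of Theorem 1.1: blocks that force many contacts

Fix $v_0\le0$ and $v>1$. Throughout this section $t\to\infty$ and
$$h=h_c+(v_0+o(1))\chi(t)\le h_c,\qquad\varepsilon=(v-v_0)\chi(t).$$
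Theorem 1.1 uses only $v_0=0$.

Given the last contact before a block $B$ and the first contact after it, the polymer induces a law on $\tau\cap B$. We call these the *local laws* of $B$. Suppose $B$ has length $r$ and one of the two contacts is within distance $Rr$ of $B$, where $R\ge1$. Comparing the jump over $B$ with the detours through it gives
$$\frac{\text{probability that }B\text{ is missed}}{\text{probability that }B\text{ is visited}}\le C\big(Re^{-X(B)}\big)^{1/\theta}.\tag{5.1}$$

Call $B$ *$J$-rich* if $X(B)\ge\log t$ and, under every local law conditioned on visiting $B$, the event $\mathcal N(B)<J$ has probability at most $1/t$.

**Proposition 5.1.** *For all large $t$ there are $r\in[e^{t/v},e^t]$ and $J$, with $\log t\le\varepsilon J\le(\log t)^3$, such that a block of length $r$ is $J$-rich with probability at least $e^{-\theta\varepsilon J}$.*

Here is the idea. We start from isolated blocks of length $e^{\sigma t}$, with $\sigma$ small, on which $X$ is nearly linear in $h$. We assemble them in trees. By (5.1), a polymer that enters such a tree visits all its branches, whatever the surrounding disorder. When trees are weighted by their numbers of contacts, their mass follows $\rho^{4\pi^2v}$. Near the blow-up time this mass is large enough to pay for further merging.

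Let $e^{-\Xi(B)/\theta}$ be the supremum, over local laws conditioned on visiting $B$, of the mean of $e^{-\varepsilon\mathcal N(B)}$. A *marking* of length $r$ consists of an event and, on that event, two marks
$$x\le X(B),\qquad0\le\xi\le\Xi(B).$$
The event and the marks must be determined by the disorder in a block $B$ of length $r$. The *measure* of the marking is
$$\mathfrak p(dx)=\mathbb E[e^{x+\xi};\ B\text{ is marked},\ x\in dx].$$
We may always discard some of the marks.

**Lemma 5.2.** *Let $g=\log R$ with $R\ge2$ an integer. Consider a marking of length $r\to\infty$ with $x\ge g+\sqrt t$ and $\xi\le t^{1/4}$. There is a marking of length $Rr$, with at most twice the largest $\xi$, whose measure is at least*
$$(1-o(1))\Big(T_g\mathfrak p+\sum_{l=1}^{R-1}\frac{R-l}{R(l+1)}\,T_{g+\log(l+1)+o(1)}(\mathfrak p*\mathfrak p)\Big).$$

*Proof.* Join $R$ blocks. If exactly one is marked, assign the marks $x-g$ and $(\xi-o(1))_+$. If exactly two are marked, at distance $l$, assign
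$$x+x'-g-\log(l+1)-o(1)\qquad\text{and}\qquad(\xi+\xi'-o(1))_+ .$$
The first mark is valid because the connecting jump has length at most $(l+1)r$.

For the second, condition on visiting the joined block. By (5.1), a marked sub-block is missed with probability at most $Ce^{-\sqrt t/\theta}$. Condition successively on the configuration outside each marked sub-block. This bounds the mean of $e^{-\varepsilon\mathcal N}$ by $e^{-(\xi+\xi')/\theta}+Ce^{-\sqrt t/\theta}$, and similarly for a single marked sub-block.

By Lemma 2.2, a sub-block is marked with probability at most $Ce^{-g-\sqrt t}$. So the remaining sub-blocks are all unmarked with probability $1-o(1)$. Summing over the positions gives the formula. ∎

Say that a measure $\varpi$ on $(0,\infty)$ is *attainable at time $s$* if there are markings of length $e^{(s+o(1))t}$, with $\xi$ bounded uniformly in $t$, such that
$$\liminf_t\,t\,\mathfrak p(\varphi(\cdot/t))\ge\varpi(\varphi)$$
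for all continuous $\varphi\ge0$ with compact support in $(0,\infty)$. Put $u=4\pi^2v$ and $u_0=4\pi^2v_0$.

**Lemma 5.3.** *For small $\sigma>0$, the measure $2\rho_\sigma^{u_0}-\rho_\sigma^{2u_0-u}$ is attainable at time $\sigma$.*

*Proof.* Join $R$ blocks of length $m=n_j$, where $j=\lfloor\sigma t/k\rfloor$ and $R\to\infty$ slowly enough. Mark their union if, for some $i\in[\sqrt R,R-\sqrt R]$,
$$X_i\ge\sqrt t,\qquad\hat Y_i\le RY_i,\qquad\hat Y_l\le t^{-1/2}\ \ (l\ne i),\qquad V(B_1)\le R,\qquad V'(B_R)\le R .$$
There is at most one such $i$.

Under any local law, the factor for entering the union at its $a$-th site is between $c$ and $C(Rm/a)^{2\gamma}$ times a number independent of $a$. The same holds at the exit. Let $G$ be the event that $B_i$ is the only block visited among $B_2,\dots,B_{R-1}$. By (2.1), conditionally on visiting the union, the complement of $G$ has probability at most
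$$\frac{C_R\,(1+V(B_1))(1+V'(B_R))}{Y_i}\Big[1+(1+\hat Y_i)\Big(\prod_{l\ne1,i,R}(1+\hat Y_l)-1\Big)\Big]=o(1).$$

On $G$, all contacts outside $B_i$ are at distance at least $(\sqrt R-2)m$ from it. So the law of $\tau\cap B_i$ agrees with $\langle\cdot\rangle_{B_i}$ up to a factor $1+o(1)$. Let $X^-$ denote $X$ at $h-\varepsilon$, so that $\langle e^{-\varepsilon\mathcal N}\rangle^\theta=e^{X^--X}$. We may therefore assign the marks
$$x=X_i-\log R,\qquad\xi=\big(\min(X_i-X_i^-,1)-o(1)\big)_+ .$$
They satisfy
$$e^{x+\xi}\ge(1-o(1))\,R^{-1}\big(2e^{X_i}-e^{X_i^-}\big).$$

The conditions on the blocks other than $B_i$ have probability $1-o(1)$, by (3.8) and Lemma 3.6. The condition $\hat Y_i\le RY_i$ removes total mass at most $C\hat\delta_jR^{-\theta}=o(1/t)$. In $\mathbb E[e^{X^-}\varphi(X/t)]$ we may replace $X$ by $X^-$, since the event $X-X^->\sqrt t$ contributes at most $Ce^{-\sqrt t}$. Now apply Proposition 4.3 at $h$ and at $h-\varepsilon$. ∎

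**Lemma 5.4.** *Let $s<v^{-1/2}$, and let $\Lambda\ge0$ satisfy $\kappa_u+\Lambda\ge1$ on $(0,s]$. There are measures $\varpi\le\rho^u_s$, attainable at time $s$, with $\|\rho_s^u-\varpi\|_\Lambda$ arbitrarily small.*

*Proof.* By Lemma 5.2 with $g\sim\eta t$, if $\varpi$ is attainable at some time, then
$$\mathcal E\varpi=T_\eta\varpi+\int_0^\eta T_{\eta+a}(\varpi'*\varpi')\,da,\qquad\varpi'=\varpi|_{(\eta,\infty)},$$
is attainable a time $\eta$ later. Put $s_i=\sigma+i\eta$, with $\eta$ dividing $s-\sigma$. Define
$$\varpi_0=\rho_\sigma^u\wedge\big(2\rho_\sigma^{u_0}-\rho_\sigma^{2u_0-u}\big),\qquad\varpi_{i+1}=\rho^u_{s_{i+1}}\wedge\mathcal E\varpi_i,\qquad d_i=\|\rho^u_{s_i}-\varpi_i\|_\Lambda .$$

The density of $\rho_\sigma^u$ is $\sigma^{-2}$ times a smooth function of $(u\sigma^2,x/\sigma)$ that decays exponentially in $x/\sigma$. Since $d_0$ is bounded by the norm of a second difference in $u$, we get $d_0=O(\sigma^3)$.

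By (4.1) and (4.2), $\|\mathcal E\rho^u_{s_i}-\rho^u_{s_{i+1}}\|_\Lambda\le C_\sigma\eta^2$. Therefore
$$d_{i+1}\le\big(e^{\Lambda\eta}+2\eta e^{2\Lambda\eta}\|\rho^u_{s_i}\|_\Lambda\big)d_i+C_\sigma\eta^2 .$$
We have $\|\rho_r^u\|_\Lambda\le1/r+C$ on $(0,s]$. As $\eta\to0$, the final error is thus at most $C\sigma^{-2}d_0=O(\sigma)$. ∎

*Proof of Proposition 5.1.* Choose $\ell>0$ with $v^{-1/2}+13\ell<1$. By (4.2), $\rho_s^u((\ell,2\ell))\to\infty$ as $s\uparrow v^{-1/2}$. Put $\ell_i=2^{-i}\ell t$. By Lemma 5.4 there are $s\in(1/v,v^{-1/2})$ and a marking of length $e^{(s+o(1))t}$, with bounded $\xi$, for which
$$x\in[\ell_i,2\ell_i]\qquad\text{and the total mass is at least }54\,e^{2^i}/\ell_i\tag{5.2}$$
with $i=0$.

We pass from $i$ to $i+1$ as follows. Apply Lemma 5.2 with $g=\ell_i/2+o(1)$, and keep only the pairs. The new marks lie in $[\ell_i-1,4\ell_i]$, and the new mass is at least $(1-o(1))\ell_i/2$ times the square of the old one. Keep an interval of marks of length $\ell_i/4$ that carries at least $1/13$ of this mass. Move it into $[\ell_{i+1},2\ell_{i+1}]$ by applying Lemma 5.2 again, now keeping only the single terms. The resulting mass is at least
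$$\frac{\ell_i}{27}\Big(\frac{54\,e^{2^i}}{\ell_i}\Big)^2=\frac{54\,e^{2^{i+1}}}{\ell_{i+1}} .$$
The logarithm of the length has increased by at most $5\ell_i$.

Stop when $2^i$ first exceeds $2(\log t)^2$. Throughout, $\ell_i\gg\sqrt t$ and $\xi\le C(\log t)^2$, so Lemma 5.2 applies at each step. The final marks lie in at most $t^2$ unit squares. So there are numbers $x\in[\ell_i-1,2\ell_i]$ and $\xi\le C(\log t)^2$ with
$$q:=\mathbb P(X\ge x,\ \Xi\ge\xi)\ge e^{-x-\xi+(\log t)^2}.$$
Since $q\le Ce^{-x}$ by Lemma 2.2, we must have $\xi\ge(\log t)^2-C$.

Put $J=(\xi-\log t)/(\theta\varepsilon)$, and join $R=\lfloor e^x/t\rfloor$ blocks. The resulting length lies in $[e^{t/v},e^t]$. With probability at least $Rq/2\ge te^{-\xi}=e^{-\theta\varepsilon J}$, one of the blocks has $X\ge x$ and $\Xi\ge\xi$. Their union then has $X\ge\log t$.

Given a visit to the union, that block is missed with probability at most $Ct^{-1/\theta}$, by (5.1). Given a visit to that block, it has fewer than $J$ contacts with probability at most $e^{\varepsilon J-\xi/\theta}=t^{-1/\theta}$. Since $\theta<1$, the union is $J$-rich for large $t$. ∎

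## 6. Proof of Theorem 1.1: conclusion

We first identify the normalization.

**Lemma 6.1.** $\varepsilon_n\sim\chi(\log n)$.

*Proof.* By (2.2), $f(h)\le n_j^{-1}\mathbb E\log(1+\hat Y((0,n_j]))$. So Proposition 4.4 gives $f(h_c+v\chi(kj))\le e^{-kj}$ for $v<1$ and large $j$.

For $v>1$, use Proposition 5.1 at $h=h_c$. The law $\langle\cdot\rangle_B$ is a limit of conditioned local laws. So a $J$-rich block has $\langle e^{\varepsilon\mathcal N}\rangle_B\ge e^{\varepsilon J}/2$, and hence $X\ge\log t+\theta\varepsilon J-1$ at $h_c+\varepsilon$. By (2.3),
$$f(h_c+v\chi(t))\ge e^{-t-(\log t)^3}.$$
The regular variation of $\chi$ completes the proof. ∎

The lower bound uses two more observations. A *train* is a sequence of $m$ consecutive $J$-rich blocks of length $r$. A *$T$-attractor* is a block $(s,s']$ with $Z_{s,s'}/w_s\ge e^{(1+\eta)T}$.

**Lemma 6.2.** *Let $\eta>0$.*

*(i) Condition on a configuration outside a train that has a contact within distance $Rr$ to its right, where $R\ge1$. For large $t$, the train carries at least $(1-2\eta)mJ$ contacts, except with probability at most $2R^{1/\theta}(2t^{-\eta})^m$.*

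*(ii) If $n\le3e^T$ is the right end of a $T$-attractor, then $P^h_{n,\omega}$ misses the attractor with probability at most $Ce^{-\eta T}$.*

*Proof.* (i) Fix a set $I$ of blocks of the train. Insert the missed blocks from right to left, using (5.1). This shows that $I$ is exactly the set of missed blocks with probability at most $R^{1/\theta}t^{-|I|}$. By successive conditioning, the probability that all blocks of $I$ are visited but have fewer than $J$ contacts is at most $t^{-|I|}$. Sum both bounds over the sets with $|I|\ge\eta m$.

(ii) Suppose the last contact before the attractor is $a$. Making no further contact has weight $K^+(n-a)\le CnK(n-a)$. Continuing through the attractor to $n$ has weight at least $cK(n-a)e^{(1+\eta)T}$. ∎

*Proof of Theorem 1.1.* By Lemma 6.1 we may replace $\varepsilon_n$ by $\chi(\log n)$. Let $a_*=0$ in the constrained case and $a_*=\theta$ in the free case. The claimed constant is $\theta^{-1}\int_{a_*}^1a^2\,da$. Fix a large integer $q$, and put $a_i=1-i/q$. The parameter $T$ runs through the integers.

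**Lower bound.** Let $q'$ be the largest index with $a_{q'}>a_*$, and take $v>1$ close to $1$. For $1\le i\le q'$, apply Proposition 5.1 at $h=h_c$ and $t=a_iT$. It provides $r_i$ and $J_i$. Consider trains of type $i$, made of
$$m_i=\Big\lfloor\frac{(a_{i-1}/v-a_i)T-\sqrt T}{\theta v\chi(a_iT)J_i}\Big\rfloor$$
such blocks. Note that $m_i\to\infty$ and $m_i\le T$.

Search $(e^T,2e^T]$ from left to right, in disjoint trials, for a train of type $1$. Once a train of type $i-1$ is found, search the next $r_{i-1}$ sites for a train of type $i$. That search has at least $e^{(a_{i-1}/v-a_i)T}/(2T)$ independent trials. Each succeeds with probability at least $e^{-(a_{i-1}/v-a_i)T+\sqrt T}$. By Borel–Cantelli, a.s. all the searches succeed for all large $T$.

In the constrained case, let $n$ be the site after the last train. In the free case, choose $p>\theta$ and $\eta>0$ with $p(1+\eta)<a_{q'}/v$. By Lemma 2.3 and (2.4), a block of some length $O(T)$ is a $T$-attractor with probability at least $ce^{-p(1+\eta)T}$. So a.s., for all large $T$, there is one among the $r_{q'}$ sites following the last train. Let $n$ be its right end. In both cases $\log n=T+O(1)$.

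Apply Lemma 6.2, proceeding from the last train to the first. With polymer probability tending to one,
$$\mathcal N_n\ge(1-2\eta)\sum_{i\le q'}m_iJ_i=\frac{(1-2\eta+o(1))\,T}{\theta v\chi(T)}\sum_{i\le q'}\Big(\frac{a_{i-1}}v-a_i\Big)a_i^2 .$$
Let $\eta\to0$, $v\downarrow1$ and $q\to\infty$.

**Upper bound.** Take $v<1$, $p<\theta$ and $\eta>0$. Put $\Delta_i=v\chi(a_{i-1}T)$ for $1\le i\le q$. For $e^{a_iT}\le d<e^{a_{i-1}T}$ put $\Delta(d)=\Delta_i$. Then $\Delta(d)$ is nonincreasing and at most $v\chi(\log d)$.

For $1\le y<e^T$, let $Z_y^*$ be $Z_y$ with $h_c$ replaced by $h_c+\Delta(y-z)$ at each site $0<z<y$. Put $R_y=Z_y^*/(w_yK(y))$. We claim that
$$\max_{y<e^T}\mathbb ER_y^p\le e^{o(T)}.\tag{6.1}$$

We may assume $y>2n_0$. Take $j$ maximal with $2n_j<y$, and split $(0,y-1]$ into its first $n_j$ sites $B$, a middle part $B'$ and its last $n_j$ sites $B''$. By (2.1), with the modified weights,
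$$R_y\le C(1+V(B))(1+\hat Y(B'))(1+V'(B'')).$$
Apply Lemma 3.6 to the outer factors and (2.2) to the middle one. This bounds $R_y$ by a constant times a product of independent factors $1+C\hat Y$. There are boundedly many for each length $n_i$ with $i\le j$, and one for a remainder shorter than $n_0$.

For large $i$, each block of length $n_i$ is at distance at least $n_i/N$ from $y$. On it the potential is therefore raised by at most $v'\chi(ki)$, where $v<v'<1$. By Proposition 4.4, the $p$-moment of the corresponding factor tends to $1$ as $i\to\infty$. This proves (6.1).

For a path whose last contact is $m<e^T$, let $H_i$ be the sum of $\Delta(m-z)$ over its contacts $z>0$ with $m-z\ge e^{a_iT}$. Let $y$ be the largest multiple of $\lceil e^{a_iT}\rceil$ not exceeding $m$. All the contacts counted in $H_i$ lie before $y$. In particular $H_i=0$ if $y=0$.

If $y>0$, condition on the first contact $y'\ge y$. For $z<y$ we have $K(y'-z)/K(y')\le CK(y-z)/K(y)$. Bounding the normalization below by the direct jump $K(y')$, we get
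$$E^{h_c,c}_{m,\omega}\big[e^{H_i}\big]\le CR_y .$$

There are at most $e^{(1-a_i)T}$ positive values of $y$. By (6.1), Markov's inequality and Borel–Cantelli, a.s. for large $T$ they all satisfy $R_y\le e^{(1-a_i+\eta)T/p}$. Hence, uniformly in $m<e^T$ and with $P^{h_c,c}_{m,\omega}$-probability $1-O(e^{-\eta T})$,
$$H_i\le\Big(\frac{1-a_i+\eta}p+\eta\Big)T\qquad(1\le i\le q).\tag{6.2}$$

Now take $T=\lfloor\log n\rfloor+1$. Conditioning on the last contact shows that (6.2) also holds under the free measure. For that measure there is the additional bound
$$E^{h_c}_{n,\omega}\big[e^{H_q}\big]\le\frac1{K^+(n)}\Big(1+\sum_{1\le m<e^T}Z_m^*\Big).$$
By (6.1), the bracket has $p$-moment at most $e^{(1-p/\theta+o(1))T}$. Also $K^+(n)\ge ce^{-\alpha T}$ and $\alpha=(1-\theta)/\theta$. Use Borel–Cantelli once more, and note that $H_i\le H_q$. In both cases we conclude that, a.s. and with polymer probability tending to one,
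$$H_i\le\Big(\frac{1-\max(a_i,a_*)}\theta+\eta'\Big)T\qquad(1\le i\le q),$$
where $\eta'\to0$ as $\eta\to0$ and $p\to\theta$.

With $H_0=0$, we have $\mathcal N_n\le1+\sum_i(H_i-H_{i-1})/\Delta_i$. The numbers $1/\Delta_i\sim a_{i-1}^2/(v\chi(T))$ are nonincreasing in $i$. Summation by parts therefore gives
$$\mathcal N_n\le\frac T{v\theta\chi(T)}\Big(\int_{a_*}^1a^2\,da+O(1/q+\eta')\Big).$$
Let $\eta'\to0$, $q\to\infty$ and $v\uparrow1$. ∎

## 7. Proof of Theorem 1.2

For (i) we use a single attractor on which the disorder is bounded, so that its large weight can only come from many contacts. For (ii) we use a single train, whose blocks now have a fixed length.

*Proof of (i).* Since $h>h_c^{\rm ann}$, we have $\mathbb EZ_\ell>1$ for some $\ell$. So there are $A<\infty$ and $p<1$ such that
$$\zeta=Z_\ell\,1\{\omega_1,\dots,\omega_\ell\le A\}$$
satisfies $\mathbb E\zeta^p>1$. Choose $\eta>0$ with $p(1+\eta)<1$. By Lemma 2.1, a block of some length $O(T)$ is a $T$-attractor with all $\omega_i\le A$ with probability at least $ce^{-p(1+\eta)T}$. So a.s., for all large $T$, there is such a block $(s,n]$ in $(e^T,2e^T]$.

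Under $P^h_{n,\omega}$, condition on the last contact $a\le s$. The continuations with at most $c_1T$ contacts in $(s,n]$ have total weight at most $K^+(s-a)e^{Cc_1T}$. The continuations that end at $n$ have total weight at least
$$cK(n-a)e^{(1+\eta)T}\ge c\,T^{-C}K^+(s-a)\,e^{\eta T}.$$
The ratio tends to zero if $Cc_1<\eta$. ∎

*Proof of (ii).* Fix a large $A$, a small $\eta>0$, and $p>\theta$ close to $\theta$. By regular variation, as $h\uparrow h_c$ we can choose $t\to\infty$ with $h=h_c-(A+o(1))\chi(t)$. Apply Proposition 5.1 with $v_0=-A$ and $v=2$, so that
$$\varepsilon=(1+2/A+o(1))(h_c-h).$$
By Lemma 2.3 and continuity, $\mathbb EZ_\ell^p>1$ for some $\ell$ once $h$ is close to $h_c$. Fix $h$ so close that this holds, that the proposition applies, and that $2t^{-\eta}<1$. The numbers $r$ and $J$ are now fixed.

Let $a=\eta$ in the constrained case, and $a=p(1+\eta)+\eta$ in the free case. Consider a train of
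$$m=\big\lfloor(1-a)T/(\theta\varepsilon J)\big\rfloor$$
blocks, followed immediately by a $T$-attractor in the free case. By (2.4), this pattern has length $O(T)$ and probability at least $ce^{-(1-\eta)T}$. So a.s. it occurs in $(e^T,2e^T]$ for all large $T$.

Let $n$ be the site after the train in the constrained case, and the right end of the attractor in the free case. Lemma 6.2 with $R=O(T)$ shows that, with polymer probability tending to one,
$$\mathcal N_n\ge(1-2\eta)mJ=(1-2\eta-o(1))\frac{1-a}{\theta\varepsilon}\log n .$$
Since $1/\theta=1+\alpha$ and $(1-\theta)/\theta=\alpha$, the claim follows by taking $A$ large, $\eta$ small and $p$ close to $\theta$. ∎

We have not shown that $(\log n)^2\varepsilon_n$ converges; this would need a rate in Lemma 4.1. Nor have we found the exact constant in front of $\log n$ at a fixed $h<h_c$. Finally, (3.2) uses the pure power in (1.1). A logarithmic correction to $K$ would enter at the same order as the main terms of Lemma 3.3, so we do not expect the exponent $3$ to survive it.
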